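# The linear Boltzmann equation for the quantum Lorentz gas with correlated scatterers

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the low density limit of a quantum particle moving among fixed scatterers with dependent positions. We assume that the configuration has a macroscopic density and uniformly integrable local counts, and that a typical scatterer cannot be located to within a wavelength from the positions of all the others. For bounded density operators, the Wigner function then converges in probability, at all kinetic times, to the solution of the linear Boltzmann equation with the full quantum cross section. No decay of correlations is required, no damping is added, the potential may have any size and sign, and the dimension is any $d\ge2$. The result covers Gibbs and determinantal processes, as well as lattices and quasicrystals whose points are displaced by a number of wavelengths that grows arbitrarily slowly. The proof removes one scatterer at a time and averages over the energy. It uses no diagrammatic expansion.

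## 1. Introduction

The quantum Lorentz gas is the Schrödinger evolution generated by
$$
H^\omega=-\tfrac12\Delta+\sum_{x\in\omega}V(\cdot-x),\tag{1}
$$
where $\omega\subset\mathbb R^d$ is a locally finite set of scatterers. In the low density limit the wavelength and the range of $V$ are of order one, $\omega$ has density of order $\varepsilon$, and the particle is observed at distances and times of order $1/\varepsilon$. The basic question is which configurations lead to the linear Boltzmann equation.

For a classical particle this question has been studied extensively. Gallavotti [6] and Boldrighini, Bunimovich and Sinai [1] treated Poisson scatterers, Spohn [18] more general random configurations, and Wennberg [19] nearly periodic ones. Marklof and Strömbergsson [12] showed that lattices and quasicrystals lead to other transport equations.

In the quantum case, after the weak coupling results of Spohn [17] and Erdős and Yau [5], the equation was derived by Eng and Erdős [4] for independent uniform scatterers and a small potential. They remark, without details, that other distributions could be allowed. Mikkelsen [13] extended their theorem to general initial states in a Poisson medium. For a lattice, Griffin and Marklof [10] predict a different limit. Griffin [9] considered general configurations, including hard-core processes and random displacement models. He obtained the Boltzmann equation after adding a damping term, which is removed only after the low density limit. As he stresses, the two limits do not commute.

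To our knowledge, the undamped problem has remained open for correlated media such as a hard-core fluid or a slightly perturbed crystal. The existing proofs expand the evolution in collision histories and rely on the factorization of expectations of random phases. Such media do not provide this factorization.

In this paper we derive the equation under a qualitative assumption: a scatterer that has been deleted cannot be found again from the remaining ones. The proof has two main steps. First, a wave field can have only boundedly many exceptional spots per scatterer, so an unpredictable scatterer misses them. Second, the part of the local density of states caused by recollisions is invariant under free transport and has finite mass, so it vanishes.

Removing one scatterer from the resolvent is the method of Marchenko and Pastur [11]. The count of exceptional spots is a form of velocity averaging [8], proved by the duality argument used for large values of Dirichlet polynomials [14]. The principle that an average over the frequency can replace mixing rates is familiar from the central limit theorem of Peligrad and Wu [15].

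Section 2 states the results and Section 3 gives applications. Section 4 contains the proofs, and Section 5 four auxiliary lemmas used in them.

## 2. Definitions, background and results

Let $d\ge2$ and let $V\in C_c^\infty(\mathbb R^d)$ be real. We write $X$ for the position operator, $P=-i\nabla$ and $H_0=P^2/2$. By $H^\omega$ we mean any measurably chosen self-adjoint extension of (1) from $C_c^\infty$. Put
$$
\operatorname{Op}(a)=a^{\rm Weyl}(\varepsilon X,P),\qquad \tau(B)=(2\pi\varepsilon)^d\operatorname{tr}B .
$$

For $p\ne0$ let $e_p(x)=e^{ip\cdot x}$. The scattering solution $\psi_p$ and the $T$-matrix are given by
$$
\psi_p=e_p-(H_0-p^2/2-i0)^{-1}V\psi_p,\qquad T(p',p)=\langle e_{p'},V\psi_p\rangle ;\tag{2}
$$
see [16]. The collision operator is
$$
\mathcal Q\beta(p)=(2\pi)^{1-d}\int|T(p',p)|^2\,\delta\big(\tfrac12p'^2-\tfrac12p^2\big)\,\big(\beta(p')-\beta(p)\big)\,dp'.\tag{3}
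$$
Given a bounded function $\rho\ge0$, the operator $\mathcal L=p\cdot\nabla_q+\rho(q)\mathcal Q$ generates a random flight. Its density solves the linear Boltzmann equation
$$
\partial_tf_t+p\cdot\nabla_qf_t=\rho\,\mathcal Q^*f_t .\tag{4}
$$

For comparison we recall the known result, in the form given in [13]. It is not used below.

**Theorem A (Eng and Erdős; Mikkelsen).** *Let $d=3$, let $\omega$ be Poisson with constant intensity $\varepsilon\rho$, and let $V\ge0$ be sufficiently small. For sufficiently regular initial wave functions with a Wigner measure, the expected Wigner function at time $t/\varepsilon$ converges to the solution of (4).*

Now let $\omega=\omega_\varepsilon$ be any random locally finite sets. A *cell* is a half-open cube of the grid $\varepsilon^{-1/d}\mathbb Z^d$, so it has volume $1/\varepsilon$. We impose three conditions.

**(A)** There is a bounded measurable $\rho\geq0$ such that, for all $g\in C_c(\mathbb R^d)$,
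$$
\varepsilon^{d-1}\sum_{x\in\omega}g(\varepsilon x)\to\int g\rho\quad\text{in probability.}
$$

**(B)** The variables $|\omega_\varepsilon\cap Q|$, indexed by $\varepsilon$ and the cells $Q$, are uniformly integrable.

**(C)** With $\Upsilon$ ranging over all measurable maps from configurations to $\mathbb R^d$,
$$
\lim_{\varepsilon\to0}\ \sup_{Q,\Upsilon}\ \mathbb E\,\#\{x\in\omega\cap Q:\ |x-\Upsilon(\omega\setminus\{x\})|\le1\}=0 .
$$

The initial states are deterministic operators $\gamma=\gamma_\varepsilon$ such that, for some $f_0\in L^1(\mathbb R^{2d})$ and all $a\in C_c^\infty(\mathbb R^{2d})$,
$$
0\le\gamma\le C,\qquad \tau(\gamma\operatorname{Op}(a))\to\int af_0,\qquad \tau(\gamma)\to\int f_0 .\tag{5}
$$

**Theorem 1.** *Assume* (A), (B), (C) *and* (5). *Then, for every $t\ge0$ and $a\in C_c^\infty(\mathbb R^{2d})$,*
$$
\tau\big(e^{-itH^\omega/\varepsilon}\,\gamma\,e^{itH^\omega/\varepsilon}\operatorname{Op}(a)\big)\longrightarrow\int af_t\quad\text{in probability},\tag{6}
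$$
*where $f_t$ solves* (4) *with initial value $f_0$.*

Since $\gamma$ need not be smooth, the theorem also applies to the pure states considered in [4], for most values of the momentum.

**Corollary 2.** *Assume* (A), (B), (C). *Let $h\in L^2\cap L^\infty$, $u_p(x)=\varepsilon^{d/2}h(\varepsilon x)e^{ip\cdot x}$ and $u_p(t)=e^{-itH^\omega/\varepsilon}u_p$. For every ball $\mathcal B$, every $t\geq0$ and every $a\in C_c^\infty$,*
$$
\int_{\mathcal B}\Big|\,\mathbb E\langle u_p(t),\operatorname{Op}(a)u_p(t)\rangle-\int|h(q)|^2(e^{t\mathcal L}a)(q,p)\,dq\,\Big|\,dp\to0 .
$$

### Discussion

Condition (C) cannot simply be dropped. Replace each point $x$ of a Poisson process by the pair $\{x,x+e\}$, with $e$ fixed. Then (A) and (B) still hold. By Theorem 1 applied to $V+V(\cdot-e)$, the limit involves the cross section of the pair, not twice that of $V$. The lattice of [10] also satisfies (A) and (B) and violates (C).

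We do not claim that (C) is necessary. It excludes, for example, the zeros of the Gaussian entire function, where a deleted point is determined by the others [7]. We obtain no rate of convergence. For pure states we obtain convergence in measure in $p$, whereas Theorem A, in the Poisson case, holds for each $p$.

## 3. Applications

### 3.1. Stationary point processes

Let $\mathcal P$ be a simple point process of finite intensity $\rho$, stationary and ergodic under $\mathbb R^d$ or $\mathbb Z^d$. The low density scaling is $\omega_\varepsilon=\varepsilon^{-1/d}\mathcal P$.

**Corollary 3.** *Suppose that for every measurable $\Upsilon$, almost surely no $x\in\mathcal P$ satisfies $x=\Upsilon(\mathcal P\setminus\{x\})$. Then* (6) *holds.*

*Proof.* The ergodic theorem gives (A), and stationarity gives (B). Disintegrate the finite measure $\mathbb E\sum_{x\in\mathcal P\cap[0,1)^d}\delta_{(x,\mathcal P\setminus\{x\})}$ as $\pi(\sigma,dx)\,\nu(d\sigma)$. The measure $\pi(\sigma,\cdot)$ has no atoms for $\nu$-almost every $\sigma$, since otherwise its heaviest atom would define a forbidden $\Upsilon$. The supremum in (C) is at most
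$$
\int\sup_y\pi\big(\sigma,\{x:|x-y|\le\varepsilon^{1/d}\}\big)\,\nu(d\sigma),
$$
which tends to zero by dominated convergence. ∎

### 3.2. Gibbs and determinantal processes

**Corollary 4.** *Let $\mathcal P$ be as in Section 3.1. Suppose that its conditional law in a unit cube, given the configuration outside, is absolutely continuous with respect to the Poisson law. Then* (6) *holds.*

*Proof.* Fix the outside configuration and the number $k$ of points inside. By Fubini's theorem, the $k$-tuples in which one point is a prescribed function of the others form a Lebesgue null set. So Corollary 3 applies. ∎

This covers every ergodic canonical or grand canonical Gibbs process of finite intensity, at any temperature and density. It also covers ergodic determinantal processes with Hermitian, locally trace class kernels on $L^2(\mathbb R^d)$, because their conditional laws are again determinantal [2].

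### 3.3. Perturbed lattices and quasicrystals

Let $\mathcal X\subset\mathbb R^d$ have boundedly many points in each unit cube. Assume that $r^d\sum_{x\in\mathcal X}g(rx)\to\rho\int g$ as $r\to0$, for all $g\in C_c$.

**Corollary 5.** *Let $\omega_\varepsilon=\{\varepsilon^{-1/d}x+\xi^\varepsilon_x:x\in\mathcal X\}$, where the $\xi_x^\varepsilon$ are independent, have no atoms, and satisfy $|\xi_x^\varepsilon|\le\varepsilon^{-1/d}$. If $\sup_{x,y}\mathbb P(|\xi^\varepsilon_x-y|\le1)\to0$, then* (6) *holds.*

*Proof.* Conditions (A) and (B) hold deterministically. Only boundedly many points can reach a given cell, and each is independent of the others. This gives (C). ∎

For instance, one may take displacements uniform in a ball, or on a segment, whose size tends to infinity arbitrarily slowly. The configuration $\varepsilon^{1/d}\omega_\varepsilon$ then converges to $\mathcal X$ itself.

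## 4. Proofs

We denote by $\|\cdot\|_1$ and $\|\cdot\|_2$ the trace and Hilbert–Schmidt norms, and use the following standard facts [3, 20]. For Schwartz symbols,
$$
\limsup_{\varepsilon\to0}\|\operatorname{Op}(a)\|\le\|a\|_\infty,\qquad\limsup_{\varepsilon\to0}\varepsilon^d\|\operatorname{Op}(a)\|_1\le C\|a\|_{L^1}.\tag{7}
$$
Multiplying $\operatorname{Op}(a)$ by a smooth function of $\varepsilon X$ or of $P$, with polynomially bounded derivatives, multiplies the symbol, up to $O(\varepsilon^{1-d})$ in trace norm. For self-adjoint $H,H'$ and $h\in C_c^\infty(\mathbb R)$,
$$
\int_{\mathbb R}\eta\,\|(H-E\mp i\eta)^{-1}u\|^2\,dE=\pi\|u\|^2,\tag{8}
$$
$$
\|e^{isH}-e^{isH'}\|_1\le|s|\,\|H-H'\|_1,\qquad\|h(H)-h(H')\|_1\le C_h\|H-H'\|_1 .\tag{9}
$$

**Proof of Theorem 1.** We may assume $\gamma\le1$. Until the end of Proposition 10 we work with a modified model:

- $V$ is a self-adjoint operator of finite rank with range in $C_c^\infty$;
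- $\omega$ satisfies (A)–(C) and lies in a ball of radius $C/\varepsilon$.

A subscript $y$ on $V$, on a function, or on a list of functions denotes translation by $y$. Thus $H^\omega=H_0+\sum_{x\in\omega}V_x$.

Write $V=FvF^*$, where $v$ is a Hermitian matrix and $F:\mathbb C^n\to L^2$ has Schwartz columns $f_1,\dots,f_n$. We call $F$ a *frame*. Any Schwartz function may be added to a frame, by padding $v$ with zeros.

Let $G_0(z)=(H_0-z)^{-1}$, $g_0(z)=F^*G_0(z)F$ and $g_0(E)=g_0(E+i0)$. Call $E>0$ *regular* if $\det(1+vg_0(E))\ne0$. This determinant is analytic in $E$ and tends to $1$ at infinity, so the other positive energies are isolated. Formulas (2) and (3) make sense at regular energies. We let $I$ be a finite union of compact intervals of regular energies, and $I'$ a neighbourhood of $I$ of the same kind.

For a configuration $\sigma$, let $G^\sigma$ be the resolvent of $H^\sigma$. We abbreviate
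$$
H=H^\omega,\quad G=G^\omega,\quad H^{(x)}=H^{\omega\setminus\{x\}},\quad G^{(x)}=G^{\omega\setminus\{x\}},\quad G_x=G^{\{x\}} .
$$
Averages over the scatterer, and over the scatterer and the energy, are denoted by
$$
\mathbb A[u]=\varepsilon^{d-1}\,\mathbb E\sum_{x\in\omega}u,\qquad\mathbb A_I[u]=\mathbb A\Big[\int_Iu\,dE\Big].
$$
By (B), $\varepsilon^{d-1}|\omega|$ is uniformly integrable, so these measures have bounded mass. The terms "in measure", "tight" and "uniformly integrable" refer to them, as $\varepsilon\to0$.

By Lemma 11 there is $R=R_\varepsilon\to\infty$ such that (C) holds with radius $R$. Moreover, all scatterers outside a set of vanishing measure are *isolated*, meaning that no other scatterer lies within distance $R$. Seen from an isolated $x$, the operator $H$ eventually agrees with $H_0+V$ on any given $C_c^\infty$ function, and $H^{(x)}$ agrees with $H_0$. Strong resolvent convergence gives, for $h\in C_0(\mathbb R)$,
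$$
F_x^*h(H)F_x\to F^*h(H_0+V)F,\qquad F_x^*h(H^{(x)})F_x\to F^*h(H_0)F\quad\text{in measure.}\tag{10}
$$

Our first lemma says that a wave emitted from a scatterer ignores the others for times much shorter than $1/\varepsilon$.

**Lemma 6.** *Let $\eta\to0$, $\eta/\varepsilon\to\infty$ and $z=E\pm i\eta$. Then*

(a) $\mathbb A_I\big[\eta\|(G-G_x)F_x\|_2^2\big]\to0$;

(b) $\mathbb A_{\mathbb R}\big[\eta\|(G^{(x)}-G_0)F_x\|_2^2\big]\to0$.

*Proof.* (a) Let $E\in I'$. Let $W,W_1:\ell^2(\omega;\mathbb C^n)\to L^2$ have the block columns
$$
\eta^{1/2}GF_x\qquad\text{and}\qquad\eta^{1/2}G_xF_x=\eta^{1/2}G_0F_x(1+vg_0(z))^{-1},
$$
respectively. The resolvent identity gives $W_1-W=W\mathcal K$, where $\mathcal K_{xx}=0$ and
$$
\mathcal K_{yx}=vF_y^*G_0F_x(1+vg_0(z))^{-1}\qquad(y\neq x).
$$
The decay of the free Green function gives
$$
\|\mathcal K_{yx}\|\le C(1+|x-y|)^{-(d-1)/2}(1+\eta|x-y|)^{-1}.\tag{11}
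$$
Since $\eta G_0^*G_0=\pm\operatorname{Im}G_0$, all blocks of $W_1^*W_1$ obey the same bound.

Let $\omega'$ consist of the isolated points lying in cells with at most $M$ points. Call a quantity *negligible* if $\varepsilon^{d-1}$ times its expectation tends to zero, uniformly on $I'$, when $\varepsilon\to0$ and then $M\to\infty$. By (B) and Lemma 11, $|\omega\setminus\omega'|$ is negligible.

Sum the square of (11) over cells. The compression $\mathcal K'$ of $\mathcal K$ to $\omega'$ satisfies
$$
\|\mathcal K'\|_2^2\le CM|\omega|\,(R^{1-d}+\varepsilon/\eta),
$$
which is negligible. Also $\mathcal K-\mathcal K'$ has rank at most $2n|\omega\setminus\omega'|$. Hence, for fixed $\theta>0$, the spectral projection $\Pi$ of $\mathcal K^*\mathcal K$ on $(\theta^2,\infty)$ has negligible rank.

In the same way, the compression of $W_1^*W_1$ to $\omega'$ is a bounded block diagonal matrix plus a matrix whose squared Hilbert–Schmidt norm is negligible. The columns of $W_1$ are bounded. Therefore $\|W_1\Pi\|_2^2$ is negligible.

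Choose a continuous $\zeta$ with $1_I\le\zeta\le1_{I'}$, and put $\|W\|_*^2=\varepsilon^{d-1}\mathbb E\int\zeta\|W\|_2^2\,dE$. By (8), $\|W\|_*\le C$. By (10), $\|W\|_*^2-\|W_1\|_*^2\to0$. We have
$$
\|(W-W_1)(1-\Pi)\|_*\le\theta\|W\|_*\le C\theta,
$$
and consequently
$$
\|W\Pi\|_*^2=\|W\|_*^2-\|W(1-\Pi)\|_*^2\le\|W_1\Pi\|_*^2+C\theta+o(1).
$$
As $\|W_1\Pi\|_*\to0$ and $\theta$ is arbitrary, (a) follows.

(b) By (a) on $I'$, together with (10) and Lemma 12, $F_x^*(G-G_x)F_x\to0$ in measure on $I$. Now
$$
GF_x=G^{(x)}F_x(1-vF_x^*GF_x),\qquad G_xF_x=G_0F_x(1-vF_x^*G_xF_x).
$$
The last matrix equals $(1+vg_0(z))^{-1}$, which is bounded with bounded inverse. Using (a) again, $\eta^{1/2}\|(G^{(x)}-G_0)F_x\|_2\to0$ in measure on every $I$.

By (8), $\eta\|G^{(x)}F_x\|_2^2$ and $\eta\|G_0F\|_2^2$ have the same integral over $\mathbb R$. The second function converges in $L^1(\mathbb R)$ to a density carried by the regular energies. Scheffé's argument now gives (b). ∎

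Write $o_K(1)$ for a quantity whose upper limit as $\varepsilon\to0$ tends to zero as $K\to\infty$. By a diagonal argument, both averages in Lemma 6 are $o_K(1)$ when $\eta=K\varepsilon$.

From now on we fix $\lambda>0$. Unless stated otherwise, resolvents are evaluated at
$$
z=E+i\lambda\varepsilon .
$$

**Lemma 7.** *The matrices $F_x^*(\operatorname{Im}G)F_x$ are uniformly integrable with respect to $\mathbb A_I$.*

*Proof.* Let $\mu=\operatorname{tr}F_x^*1_{du}(H)F_x$ and $n_K(E)=\operatorname{tr}F_x^*\operatorname{Im}G(E+iK\varepsilon)F_x$. By Lemma 6(a), there is $C_0$, independent of $K$, with $\mathbb A_{I'}[(n_K-C_0)_+]=o_K(1)$.

Cut a neighbourhood of $I$ inside $I'$ into intervals $\Delta$ of length $K\varepsilon$. Each satisfies $\mu(\Delta)\le2\int_\Delta n_K$. The intervals with $\mu(\Delta)>4C_0|\Delta|$ therefore carry total mass at most $4\int_{I'}(n_K-C_0)_+$. So they contribute $o_K(1)$, in mean, to $\operatorname{tr}F_x^*(\operatorname{Im}G)F_x$. The other intervals contribute at most a constant depending on $K$. The rest of the line contributes $O(\varepsilon)$ on $I$. ∎

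Fix an even probability density $\varphi\in C_c^\infty$ supported in the unit ball, and let $\varphi^\delta=\delta^{-d}\varphi(\cdot/\delta)$. Define the macroscopic local average
$$
\mathcal M_\delta u(y)=\int\varepsilon^d\varphi^\delta(\varepsilon(y'-y))\,u(y')\,dy'.
$$
The next proposition plays the role of molecular chaos. After a scatterer is removed, the field at its position is the same as at a generic position nearby.

**Proposition 8.** *Let $B=B_\varepsilon$ be deterministic operators with $\|B\|\le1$, and put*
$$
\Psi^\sigma(y,E)=\varepsilon F_y^*G^\sigma B(G^\sigma)^*F_y .
$$
*Then*
$$
\lim_{\delta\to0}\limsup_{\varepsilon\to0}\ \mathbb A_I\big\|\Psi^{\omega\setminus\{x\}}(x,E)-\mathcal M_\delta\Psi^\omega(x,E)\big\|=0 .
$$

*Proof. Step 1: free test waves.* Let $\eta=K\varepsilon$ and
$$
w_y=\varepsilon^{-1/2}\chi\big((H_0-E)/\varepsilon\big)F_y,\qquad\chi(u)=\frac{iK}{u+iK}.
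$$
We claim that for every $\sigma$ and $y$,
$$
\int_{\mathbb R}\big\|(G^\sigma)^*(\varepsilon^{1/2}F_y-\varepsilon w_y)\big\|_2^2\,dE\le\frac CK+C\eta\int_0^\infty e^{-\eta s}\big\|(e^{isH^\sigma}-e^{isH_0})F_y\big\|_2^2\,ds.\tag{12}
$$
Indeed, $F_y-\varepsilon^{1/2}w_y$ equals
$$
(H^\sigma-E)G^\sigma(E-i\eta)F_y+\eta\int_0^\infty e^{-\eta s-isE}(e^{isH^\sigma}-e^{isH_0})F_y\,ds .
$$
For the first term use $\|(G^\sigma)^*(H^\sigma-E)\|\le1$ and (8). For the second use Minkowski's inequality and (8).

For $\sigma=\omega\setminus\{x\}$ and $y=x$, the right side of (12) has $\mathbb A$-average $o_K(1)$, by Plancherel's theorem and Lemma 6(b).

For $\sigma=\omega$, the operator $\int F_yF_y^*\,dy$ is bounded, so (9) gives
$$
\int\|(e^{isH}-e^{isH_0})F_y\|_2^2\,dy\le C\|e^{isH}-e^{isH_0}\|_2^2\le Cs|\omega| .
$$
By (A), with probability tending to one, $\varepsilon^{d-1}\sum_x\varphi^\delta(\varepsilon(y-x))\le\|\rho\|_\infty+1$ for all $y$. Hence $\mathcal M_\delta$ of the right side of (12), evaluated at $x$, has $\mathbb A$-average at most $C/K+o(1)$. Here $C$ does not depend on $\delta$.

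By the Cauchy–Schwarz inequality and (8), it suffices to prove the proposition, for fixed $K$, with $\Psi^\sigma$ replaced by
$$
\Phi^\sigma(y,E)=w_y^*B_E^\sigma w_y,\qquad B_E^\sigma=\varepsilon^2G^\sigma B(G^\sigma)^* .
$$
Note that $\|B_E^\sigma\|\le\lambda^{-2}$. The spectral density of $F$ for $H_0$ is bounded near $I$. So $\|w_y\|\leq C$, and approximating $\chi$ in $L^2$ changes $w_y$ by arbitrarily little when $\varepsilon$ is small. We may therefore assume $\chi\in C_c^\infty$.

*Step 2: the effect of one scatterer.* Put
$$
D^\sigma(y)=\int_I\|\Phi^\sigma-\mathcal M_\delta\Phi^\sigma\|(y,E)\,dE .
$$
This function is bounded and continuous in $y$. The operator $B_E^\omega-B_E^{\omega\setminus\{x\}}$ has rank at most $2n$, and hence bounded trace norm. Since $\|\int w_yw_y^*\,dy\|\le C/\varepsilon$, we get
$$
\big\|\mathcal M_\delta(\Phi^\omega-\Phi^{\omega\setminus\{x\}})\big\|\le C_\delta\,\varepsilon^{d-1}.
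$$
It remains to show that $\mathbb A[D^{\omega\setminus\{x\}}(x)]\to0$, as $\varepsilon\to0$ and then $\delta\to0$.

Let $y_1,\dots,y_J$ have mutual distances greater than $R$. By (19) in Lemma 13,
$$
\Big\|\sum_iw_{y_i}w_{y_i}^*\Big\|\le C\big(1+JR^{-(d-1)/2}\big).
$$
Hence, with $C_1$ independent of $J$ and $\delta$, and for small $\varepsilon$,
$$
\sum_{i\le J}D^{\omega\setminus\{x\}}(y_i)\le\sum_{i\le J}D^\omega(y_i)+C_1 .\tag{13}
$$

*Step 3: guessing.* Fix $\theta>0$ and $J\ge2C_1/\theta$. Call a cell *rich* if it contains points $y_1,\dots,y_J$, at mutual distances greater than $R$, with $\sum_iD^\omega(y_i)\ge J\theta/2$. By Lemma 13, $\varepsilon^{d-1}$ times the number of rich cells tends to zero, uniformly in $\omega$, as $\varepsilon\to0$, $\delta\to0$ and $J\to\infty$ in this order. By (B), so does the $\mathbb A$-measure of the scatterers lying in rich cells.

Given a cell $Q$ and a configuration $\sigma$, consider the relatively open set $Z=\{y\in Q:D^\sigma(y)>\theta\}$. From a fixed dense sequence in $Q$, select successively the first point that lies in $Z$ and is at distance greater than $R$ from those already selected. Stop after $J$ points, or when no such point exists. The selected points are measurable functions of $\sigma$.

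Take $\sigma=\omega\setminus\{x\}$ with $x\in Q$. If $J$ points are selected, then $Q$ is rich by (13). Otherwise every point of $Z$ is within distance $R$ of a selected point.

Thus, if $D^{\omega\setminus\{x\}}(x)>\theta$ and $Q$ is not rich, then $x$ is found to within $R$ by one of $J$ guesses based on $\omega\setminus\{x\}$. By (C) with radius $R$, this event has vanishing measure. Since $D^\sigma$ is bounded and $\theta$ is arbitrary, the proof is complete. ∎

The local averages are macroscopic observables. For a matrix $m$ put $m[p]=\langle F^*e_p,mF^*e_p\rangle$. For any bounded operator $B$,
$$
\operatorname{tr}\big(m\,\mathcal M_\delta(F_\cdot^*BF_\cdot)(y)\big)=\operatorname{tr}(BA_y^m),\qquad A_y^m=\varepsilon^d\sum_{j,k}m_{jk}\,\hat f_j(P)\,\varphi^\delta(\varepsilon(X-y))\,\hat f_k(P)^* .
$$
By the symbolic calculus,
$$
\big\|A_y^m-\varepsilon^d\operatorname{Op}\big(\varphi^\delta(q-\varepsilon y)\,m[p]\big)\big\|_1\le C_\delta\,\varepsilon.\tag{14}
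$$
Errors in trace norm are harmless after integration over $E$. Indeed, (8) gives, for $\|B\|\le1$,
$$
\int_{\mathbb R}\varepsilon\,|\operatorname{tr}(GBG^*Z)|\,dE\le\frac\pi\lambda\|Z\|_1 .\tag{15}
$$

We can now exclude recollisions.

**Proposition 9.** *Let $g_x=F_x^*G^{(x)}F_x$. Then $\mathbb A_I\|\operatorname{Im}g_x-\operatorname{Im}g_0(E)\|\to0$, and $g_x\to g_0(E)$ in measure on $I$.*

*Proof.* We use Proposition 8 with $B=1$, so that $\lambda\Psi^\sigma(y,E)=F_y^*(\operatorname{Im}G^\sigma)F_y$.

*Step 1: the collision term of $\operatorname{Im}G$ vanishes.* Let $\beta\in C_c^\infty(\mathbb R^d)$ be real. In a frame enlarged by the functions $\beta(P)f_j$, each operator $[\beta(P),|f_j\rangle\langle f_k|]$ is represented by a matrix $m$ with $m[p]=0$. Proposition 8, (14) and (15) therefore give
$$
\mathbb A_{I'}\big\|F_x^*[\operatorname{Im}G^{(x)},\beta(P)]F_x\big\|\to0 .
$$
By (10) and Lemma 12, $c_x=F_x^*[G^{(x)},\beta(P)]F_x\to0$ in measure on $I$.

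Let $t_x=v-vF_x^*GF_xv$, which is tight by Lemma 12. The resolvent identity gives $GF_xv=G^{(x)}F_xt_x$ and $vF_x^*G=t_xF_x^*G^{(x)}$. Hence
$$
\operatorname{tr}\big(G[V_x,\beta(P)]\big)=-\operatorname{tr}(t_xc_x)\to0\quad\text{in measure.}
$$
The operator $i[V_x,\beta(P)]$ is self-adjoint. Taking imaginary parts and using Lemma 7 for the enlarged frame, we obtain
$$
\mathbb A_I\big|\operatorname{tr}\big((\operatorname{Im}G)\,i[V_x,\beta(P)]\big)\big|\to0.\tag{16}
$$

*Step 2: invariance under free transport.* Let $\Delta_E=\operatorname{Im}G-\operatorname{Im}G_0$. On Schwartz symbols consider the seminorm
$$
\mathcal N(b)=\limsup_{\varepsilon\to0}\ \varepsilon^d\,\mathbb E\int_I|\operatorname{tr}(\Delta_E\operatorname{Op}(b))|\,dE .
$$
The operator $\Delta_E$ has rank at most $2n|\omega|$ and norm at most $2/(\lambda\varepsilon)$. So (7) gives $\mathcal N(b)\le C\|b\|_\infty$. By (7) and (15), also $\mathcal N(b)\le C\|b\|_{L^1}$.

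Let $a(q,p)=\alpha(q)\beta(p)$ with real $\alpha,\beta\in C_c^\infty$, and let $A=\alpha(\varepsilon X)\beta(P)$. In trace norm,
$$
i[H_0,A]=\varepsilon\operatorname{Op}(p\cdot\nabla_qa)+O(\varepsilon^{2-d}),\qquad[V_x,A]=\alpha(\varepsilon x)[V_x,\beta(P)]+O(\varepsilon).\tag{17}
$$
Since $\operatorname{tr}((\operatorname{Im}G)[H,A])=0=\operatorname{tr}((\operatorname{Im}G_0)[H_0,A])$, we have
$$
\operatorname{tr}(\Delta_E\,i[H_0,A])=-\sum_{x\in\omega}\operatorname{tr}\big((\operatorname{Im}G)\,i[V_x,A]\big).
$$
Multiply by $\varepsilon^{d-1}$ and use (15), (16) and (17). This gives $\mathcal N(p\cdot\nabla_qa)=0$. By approximation in $C^1$, the same holds for all $a\in C_c^\infty(\mathbb R^{2d})$.

Let $b\in C_c^\infty$ vanish near $p=0$, and put $b_L(q,p)=L^{-1}\int_0^Lb(q+sp,p)\,ds$. Then
$$
b_L-b=p\cdot\nabla_q\int_0^L(1-s/L)\,b(q+sp,p)\,ds,\qquad\|b_L\|_\infty\le C/L .
$$
So $\mathcal N(b)=\mathcal N(b_L)\to0$ as $L\to\infty$. Such $b$ are dense in $L^1$, and therefore $\mathcal N=0$.

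*Step 3: conclusion.* By Step 2 and (14),
$$
\mathbb E\int_I\big\|\lambda\mathcal M_\delta\Psi^\omega(y,E)-\operatorname{Im}g_0(z)\big\|\,dE\to0
$$
for each fixed value of $\varepsilon y$. The energy integral is bounded and, by (15), Lipschitz in $\varepsilon y$ with a deterministic constant. So the convergence persists with the supremum over $|y|\le C/\varepsilon$ inside the expectation, and we may put $y=x$ and apply $\mathbb A$.

Proposition 8 now gives the first assertion. The second follows from the first on $I'$, by (10) and Lemma 12. ∎

**Proposition 10.** *Convergence* (6) *holds in the modified model.*

*Proof.* Let $\zeta\in C_c^\infty$ take values in $[0,1]$ and be supported in the interior of $I$. Put $\gamma^\zeta=\zeta(H)\gamma\zeta(H)$. By (5) and (9), its limiting Wigner function is $f_0^\zeta=\zeta(p^2/2)^2f_0$. Consider the Laplace transform
$$
\Gamma=\int_0^\infty e^{-2\lambda s}\,e^{-isH/\varepsilon}\gamma^\zeta e^{isH/\varepsilon}\,ds=\frac\varepsilon{2\pi}\int_{\mathbb R}G\gamma^\zeta G^*\,dE .
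$$
Take $a=\alpha\beta$ and $A$ as in (17). Choose the frame so that $i[V,\beta(P)]=FmF^*$. The identity $2\lambda\Gamma+i\varepsilon^{-1}[H,\Gamma]=\gamma^\zeta$ and (17) give
$$
\tau\big(\Gamma\operatorname{Op}(2\lambda a-p\cdot\nabla_qa)\big)-\int af_0^\zeta=(2\pi)^d\varepsilon^{d-1}\sum_{x\in\omega}\alpha(\varepsilon x)\operatorname{tr}(mF_x^*\Gamma F_x)+o(1).\tag{18}
$$
Here and below, errors tend to zero in probability.

For $h\in C_c^\infty(\mathbb R)$, the spectral theorem gives
$$
\int\varepsilon\|(h(H)-h(E))G^*u\|^2\,dE\le C_h\,\varepsilon\|u\|^2 .
$$
Consequently, for trace class $Z$,
$$
\frac1{2\pi}\int\zeta(E)^2h(E)\,\varepsilon\operatorname{tr}(G\gamma G^*Z)\,dE=\operatorname{tr}(\Gamma h(H)Z)+O(\varepsilon^{1/2}\|Z\|_1).\tag{$*$}
$$

First apply $(*)$ with $h=1$ on $I$ and $Z=F_xmF_x^*$. Let $\Psi$ be as in Proposition 8 with $B=\gamma$. Since $F_x^*G=S_xF_x^*G^{(x)}$ with $S_x=(1+g_xv)^{-1}$, we have
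$$
\varepsilon F_x^*G\gamma G^*F_x=S_x\,\Psi^{\omega\setminus\{x\}}(x,E)\,S_x^* .
$$
By Proposition 9, $S_x\to S(E)=(1+g_0(E)v)^{-1}$ in measure. The left side is uniformly integrable by Lemma 7. So is $\Psi^{\omega\setminus\{x\}}(x,E)\le\lambda^{-1}\operatorname{Im}g_x$, by Proposition 9.

We may thus replace $S_x$ by $S(E)$ and then use Proposition 8. With $M(E)=S(E)^*mS(E)$, the trace on the right of (18) is replaced by
$$
\frac1{2\pi}\int\zeta(E)^2\operatorname{tr}\big(M(E)\,\mathcal M_\delta\Psi^\omega(x,E)\big)\,dE .
$$
The total error vanishes as $\varepsilon\to0$ and then $\delta\to0$.

Now apply $(*)$ to each entry of $M$, smoothly cut off outside $I$. Replace $h(H)$ by $h(H_0)$ using (9), and apply (14). The last expression becomes
$$
\varepsilon^d\operatorname{tr}\big(\Gamma\operatorname{Op}(\varphi^\delta(q-\varepsilon x)\,\ell(p))\big)+o(1),
$$
where $\ell(p)=M(p^2/2)[p]$ for $p^2/2\in I$.

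We identify $\ell$. By (2), $S(p^2/2)F^*e_p=F^*\psi_p$. So, with $u=V\psi_p$,
$$
\ell(p)=\langle\psi_p,i[V,\beta(P)]\psi_p\rangle=-2\operatorname{Im}\langle u,\beta(P)\psi_p\rangle .
$$
As $\langle u,\psi_p\rangle$ is real, we may replace $\beta(P)$ by $\beta(P)-\beta(p)$, which annihilates $e_p$. Inserting (2) gives
$$
\ell(p)=2\operatorname{Im}\big\langle u,(\beta(P)-\beta(p))\,G_0(p^2/2+i0)\,u\big\rangle=\mathcal Q\beta(p).
$$

By (A), $\varepsilon^{d-1}\sum_x\alpha(\varepsilon x)\varphi^\delta(q-\varepsilon x)\to(\alpha\rho)*\varphi^\delta(q)$, together with all derivatives. By (7), the functionals $b\mapsto\tau(\Gamma\operatorname{Op}(b))$ have subsequential limits in law, and each limit is a random function $f^\lambda\in L^1\cap L^\infty$. By (9), $f^\lambda$ is supported where $p^2/2\in\operatorname{supp}\zeta$. Letting $\varepsilon\to0$ and then $\delta\to0$ in (18), for a countable dense family of $\alpha$ and $\beta$, we find that almost surely
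$$
(2\lambda+p\cdot\nabla_q)f^\lambda=f_0^\zeta+\rho\,\mathcal Q^*f^\lambda .
$$
On these energies $\rho\mathcal Q^*$ is bounded on $L^1$, while $(2\lambda+p\cdot\nabla_q)^{-1}$ has norm $1/(2\lambda)$. So for large $\lambda$ the solution is unique. It is the Laplace transform of the solution of (4) started from $f_0^\zeta$.

By (17), the bounded functions $t\mapsto\tau(e^{-itH/\varepsilon}\gamma^\zeta e^{itH/\varepsilon}A)$ have Lipschitz constant at most $C(1+\varepsilon^{d-1}|\omega|)$. They are therefore tight, and uniqueness of the Laplace transform identifies their limit. This proves (6) for $\gamma^\zeta$ and product symbols. By (7) it extends to all $a\in C_c^\infty$.

Finally,
$$
\tau(|\gamma-\gamma^\zeta|)\le2\,\tau(\gamma)^{1/2}\,\tau\big(\gamma(1-\zeta(H))^2\big)^{1/2},
$$
and the last trace tends to $\int(1-\zeta(p^2/2))^2f_0$. Almost every positive energy is regular, so $I$ and $\zeta$ can be chosen to make this integral arbitrarily small. ∎

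**End of the proof of Theorem 1.** We return to the potential $V$ and the full configuration. Choose $\vartheta\in C_c^\infty$ real and equal to $1$ on $\operatorname{supp}V$, and a cube containing $\operatorname{supp}\vartheta$ in its interior. Let $\Pi_j$ be the projection on the Fourier modes of that cube of order at most $j$, and put
$$
V^j=\vartheta\,\Pi_jV\Pi_j\,\vartheta .
$$
These operators are self-adjoint and of finite rank, with range in $C_c^\infty$. They are bounded on every Sobolev space uniformly in $j$, and they converge strongly to $V$.

Let $\Lambda_L$ be the union of the cells meeting the ball $\{|x|\le2L/\varepsilon\}$. The configuration $\omega\cap\Lambda_L$ satisfies (A)–(C), with density $\rho1_{\{|q|\le2L\}}$. So Proposition 10 applies to
$$
H^{L,j}=H_0+\sum_{x\in\omega\cap\Lambda_L}V^j_x .
$$
By Lemma 14, replacing $H^\omega$ by $H^{L,j}$ changes the left side of (6) by an error that vanishes in probability as $\varepsilon\to0$, $j\to\infty$ and $L\to\infty$, in this order.

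On $L^2$ of the cube, $G_0(E+i0)$ is compact and norm continuous in $E>0$. The operator $1+G_0(E+i0)V$ is invertible there for every $E>0$, by Rellich's uniqueness theorem. Hence the $T$-matrices of $V^j$ converge to that of $V$, locally uniformly on the energy shells. The collision series for (4) shows that the corresponding solutions converge to $f_t$ in $L^1$, as $j\to\infty$ and then $L\to\infty$. ∎

**Proof of Corollary 2.** We may take $a$ real. Let $\theta_\varepsilon$ be the indicator of the set of $p\in\mathcal B$ at which the difference inside the absolute value is positive. Along a subsequence, $\theta_\varepsilon\to\theta$ weakly* in $L^\infty$. The deterministic operators $\gamma=h(\varepsilon X)\theta_\varepsilon(P)h(\varepsilon X)^*$ satisfy
$$
\tau(\gamma B)=\int\theta_\varepsilon(p)\,\langle u_p,Bu_p\rangle\,dp .
$$
Hence (5) holds with $f_0=|h(q)|^2\theta(p)$. By Theorem 1 and bounded convergence, the integral of the positive part of the difference tends to zero. The negative part is treated in the same way. ∎

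## 5. Technical results

**Lemma 11.** *Assume* (B) *and* (C). *There is $R=R_\varepsilon\to\infty$, with $R\le\varepsilon^{-1/d}$, such that* (C) *holds with radius $R$ in place of $1$. The expected number of non-isolated points in a cell tends to zero, uniformly over cells.*

*Proof.* Cover a ball of radius $R$ by $CR^d$ unit balls and translate the guess. This increases the supremum in (C) by a factor at most $CR^d$. So it suffices to let $R$ grow slowly enough.

Let $Q^*$ be the union of $Q$ and its neighbours. If $|\omega\cap Q^*|\le M$, a non-isolated $x\in Q$ is found to within $R$ by one of $M$ guesses, namely the points of $(\omega\setminus\{x\})\cap Q^*$ in lexicographic order. The event $|\omega\cap Q^*|>M$ contributes uniformly little for large $M$, by (B). ∎

In the next lemma $\mathsf p_\eta$ is the Poisson kernel, and $\mathbb A$, $I$, $I'$ are as in Section 4.

**Lemma 12.** *Let $\nu$ be complex measures on $\mathbb R$, depending on $(\varepsilon,\omega,x)$, with uniformly bounded total variation, and let $\eta\to0$. Then*
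$$
\mathcal C\nu(E)=\int\frac{\nu(du)}{u-E-i\eta}
$$
*is tight. Suppose also that $\mathbb A_{I'}|\mathsf p_\eta*\nu|\to0$, and that $\int h\,d\nu\to0$ in measure for each $h\in C_0(\mathbb R)$. Then $\mathcal C\nu\to0$ in measure on $I$.*

*Proof.* The function $\mathcal C\nu$ is the boundary Cauchy transform of $\mathsf p_\eta*\nu$. Kolmogorov's weak type $(1,1)$ inequality gives tightness.

Take a continuous $\zeta$ supported in $I'$ and equal to $1$ near $I$. The transform of $\zeta\cdot(\mathsf p_\eta*\nu)$ tends to zero in measure, by the same inequality. For $E\in I$, the transform of the remainder is $\int\mathsf p_\eta*h_E\,d\nu$, where $h_E(u)=(1-\zeta(u))/(u-E)$ belongs to $C_0(\mathbb R)$. Since $\mathsf p_\eta*h_E\to h_E$ uniformly, this also tends to zero in measure. ∎

The following deterministic estimate counts the exceptional spots of a wave field.

**Lemma 13.** *Let $I\subset(0,\infty)$ be a finite union of compact intervals, let $\chi\in C_c^\infty(\mathbb R)$, and let $f,f'$ be Schwartz functions. Put $w_y=\varepsilon^{-1/2}\chi((H_0-E)/\varepsilon)f_y$, and define $w'_y$ likewise from $f'$. Then, for $E\in I$ and small $\varepsilon$,*
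$$
|\langle w_y,w_{y'}\rangle|\le C(1+|y-y'|)^{-(d-1)/2}.\tag{19}
$$
*Let $Y$ range over the subsets of a ball of radius $C/\varepsilon$ about the origin that have at most $J$ points in each cell, with points of the same cell at distances greater than $R_\varepsilon\to\infty$. Let $\Phi(y,E)=\langle w_y,B_Ew_y'\rangle$ with $\|B_E\|\le1$. Then*
$$
\lim_{J\to\infty}\limsup_{\delta\to0}\limsup_{\varepsilon\to0}\ \sup_{Y,B}\ \frac{\varepsilon^{d-1}}J\sum_{y\in Y}\int_I|\Phi-\mathcal M_\delta\Phi|(y,E)\,dE=0 .
$$

*Proof.* Put $\kappa=\sqrt{2E}$ and $\kappa_u=\sqrt{2(E+\varepsilon u)}$. In polar coordinates,
$$
\langle w_y,w_0\rangle=(2\pi)^{-d}\int|\chi(u)|^2\kappa_u^{d-2}\int_{S^{d-1}}e^{i\kappa_uy\cdot\theta}|\hat f(\kappa_u\theta)|^2\,d\theta\,du .
$$
Stationary phase on the sphere gives (19). It also shows that $k(y)=\langle w_y,w_0\rangle\langle w_0',w_y'\rangle$ satisfies
$$
k(y)=\varepsilon^{d-1}\Big(c_0(\varepsilon y,E)+\sum_\pm c_\pm(\varepsilon y,E)\,e^{\pm2i\kappa|y|}+o(1)\Big),\tag{20}
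$$
uniformly for $E\in I$ and $\varepsilon y$ in compact subsets of $\mathbb R^d\setminus\{0\}$. The functions $c_0,c_\pm$ are continuous there.

Let $\mathfrak m_y$ be the probability measure defining $\mathcal M_\delta$ at $y$. For suitable phases $\vartheta_y$, depending on $E$, the sum over $Y$ at energy $E$ equals $\operatorname{tr}(B_E\Theta)$, where
$$
\Theta=\int|w'_y\rangle\langle w_y|\,\nu(dy),\qquad\nu=\sum_{y\in Y}\vartheta_y(\delta_y-\mathfrak m_y).
$$
We have $|\nu|\le\mu:=\sum_{y\in Y}(\delta_y+\mathfrak m_y)$. The measure $\mu$ does not depend on $E$, has mass at most $CJ\varepsilon^{1-d}$, and its continuous part has density at most $CJ\varepsilon$.

The range of $\Theta$ lies in the shell $|H_0-E|\le C\varepsilon$. Moreover $\||\varepsilon X|w_y'\|\le C$ on the support of $\mu$, and
$$
\big\|1_{\{|X|\le L/\varepsilon\}}1_{\{|H_0-E|\le C\varepsilon\}}\big\|_2^2\le CL^d\varepsilon^{1-d}.
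$$
Splitting space at $|X|=L/\varepsilon$, we obtain
$$
\frac{\varepsilon^{d-1}}J\|\Theta\|_1\le\frac CL+CL^{d/2}\,\Sigma^{1/2},\qquad\Sigma=\frac{\varepsilon^{d-1}}{J^2}\iint k(y-y')\,\nu(dy)\,\bar\nu(dy').
$$
It suffices to show that $\int_I\Sigma\,dE$ vanishes in the stated order of limits. Using a continuous cutoff, split $k$ into a near part supported in $\varepsilon|y|\le2r$ and a far part supported in $\varepsilon|y|\ge r$.

For the near part use $|k(y)|\le C(1+|y|)^{1-d}$. Each cell contains at most one point of $Y$ within distance $R/2$ of a given point. Summing over cells, the contribution to $\Sigma$ is at most $C(1/J+r)+o(1)$.

For the far part use (20). The term $c_0$ is uniformly continuous, and each $\delta_y-\mathfrak m_y$ has mass zero and macroscopic diameter at most $2\delta$. So its contribution tends to zero with $\delta$, for fixed $r$.

It remains to treat the oscillating terms. Let $\tilde\mu$ be the image of $\varepsilon^{d-1}J^{-1}\mu$ under $y\mapsto\varepsilon y$. Let $O$ be the operator on $L^2(\tilde\mu)$ whose kernel is the far part of $c_\pm(q-q',E)e^{\pm2i\kappa|q-q'|/\varepsilon}$. The contribution to $\Sigma$ is at most
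$$
C\|O\|\le C\big(\operatorname{tr}(O^*O)^2\big)^{1/4}.
$$
This trace is an integral against $\tilde\mu^{\otimes4}$, with a continuous amplitude and the phase $\mp2\kappa\,\phi/\varepsilon$, where
$$
\phi=|q_1-q_2|-|q_2-q_3|+|q_3-q_4|-|q_4-q_1| .
$$
On $\{|\phi|\ge\theta\}$, the integral over $E$ tends to zero uniformly, by the Riemann–Lebesgue lemma. Every weak limit of $\tilde\mu$ has a bounded density, and $\phi\ne0$ almost everywhere because $d\ge2$. So the set $\{|\phi|\le\theta\}$ contributes arbitrarily little when $\theta$ is small. The oscillating terms therefore vanish as $\varepsilon\to0$.

Letting $\varepsilon\to0$, $\delta\to0$, $r\to0$, $J\to\infty$ and finally $L\to\infty$ completes the proof. ∎

The last lemma is the reduction used at the end of the proof of Theorem 1.

**Lemma 14.** *Under the assumptions of Theorem 1, for every $t\geq0$,*
$$
\varepsilon^d\big\|(e^{-itH^\omega/\varepsilon}-e^{-itH^{L,j}/\varepsilon})\gamma^{1/2}\big\|_2^2\to0
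$$
*in probability, as $\varepsilon\to0$, $j\to\infty$ and $L\to\infty$ in this order.*

*Proof.* Let $\omega'$ consist of the points of $\omega\cap\Lambda_L$ that are isolated in $\omega$, and let $N_b$ be the number of its other points. By Lemma 11, $\varepsilon^{d-1}\mathbb EN_b\to0$. By (9), we may replace $H^{L,j}$ by
$$
H'=H_0+\sum_{x\in\omega'}V^j_x .
$$
The supports in this sum are disjoint, so it is bounded on each Sobolev space, uniformly in $\omega$, $L$ and $j$. Fix $\zeta\in C_c^\infty(\mathbb R)$ with $0\le\zeta\le1$, and an integer $k$ with $2k>d+1$. With $\langle P\rangle=(1+P^2)^{1/2}$, it follows that $\|\langle P\rangle^{2k}\zeta(H')\|\le C$ with the same uniformity.

We use a cutoff $\Xi=\xi(\varepsilon X/L)\,\Xi_0(X)$, where both factors take values in $[0,1]$:

- $\xi$ is smooth, equal to $1$ near the origin, and supported in the unit ball;
- $\Xi_0$ has uniformly bounded derivatives, vanishes on the supports of the non-isolated scatterers, and equals $1$ outside a fixed neighbourhood of them.

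For small $\varepsilon$, $\Xi_0=1$ near $\omega'$. The operator $\Xi$ maps the Sobolev space $H^2$ into the domain of $H^\omega$, and
$$
H^\omega\Xi-\Xi H'=[H_0,\Xi]+\xi(\varepsilon X/L)\sum_{x\in\omega'}(V_x-V_x^j).
$$

Multiply this identity on the right by $\zeta(H')$. The terms containing a derivative of $\xi$ have operator norm at most $C\varepsilon/L$. The other terms of the commutator have trace norm at most $CN_b$, since $1_{\rm cube}\langle P\rangle^{1-2k}$ is trace class for a unit cube. The sum has trace norm at most $C\epsilon_j|\omega'|$, where
$$
\epsilon_j=\|(V-V^j)\langle P\rangle^{-2k}\|_1\to0 .
$$
The convergence holds because $V^j\to V$ strongly and the supports stay in a fixed cube.

Now let
$$
h(s)=\tau\big(\gamma^{1/2}e^{isH^\omega}\,\Xi\,e^{-isH'}\zeta(H')\gamma^{1/2}\big).
$$
Differentiating in $s$ and using these bounds gives
$$
|h(t/\varepsilon)-h(0)|\le Ct\big(L^{-1}+\varepsilon^{d-1}N_b+\epsilon_j\,\varepsilon^{d-1}|\omega'|\big).
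$$
The right side vanishes in probability in the stated order of limits.

By (9), the bound on $N_b$ and (5), we have $h(0)\to\int\xi(q/L)\zeta(p^2/2)f_0$. This is arbitrarily close to $\lim\tau(\gamma)$ if $\zeta=1$ on a long interval and $L$ is large. Hence $h(t/\varepsilon)$ is arbitrarily close to $\tau(\gamma)$.

Work in the norm $\tau(Z^*Z)^{1/2}$, and put $Z=e^{-itH'/\varepsilon}\gamma^{1/2}$. We have shown that the Cauchy–Schwarz inequality for $e^{-itH^\omega/\varepsilon}\gamma^{1/2}$ and $\Xi\zeta(H')Z$ is nearly an equality, and that $\Xi\zeta(H')Z$ has nearly the norm of $Z$. So these two operators are close. Since $\Xi$ and $\zeta(H')$ lie between $0$ and $1$, the near equality of norms also forces $\Xi\zeta(H')Z$ to be close to $Z$. ∎
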